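\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\ZH{\widehat{\mathbb Z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{thm}

\title{On Fake Hypersurfaces of Prime Degree and of Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Projective spaces and odd dimensional quadrics are determined, among projective manifolds, by their topology. We show that nothing of the kind holds for hypersurfaces of large degree. We call fake hypersurface a canonically polarized manifold that is diffeomorphic to a hypersurface without being a hypersurface or a limit of hypersurfaces. We prove that in every dimension $n\geq 3$ fake hypersurfaces exist for a set of degrees of density one, and that the number of irreducible components of the moduli space containing them grows faster than any power of the degree. If $n\neq 4$ they also belong to many deformation types. In dimension three we obtain these results for every sufficiently large degree, prime degrees included. Thus the topological form of Mori's question on hypersurfaces of prime degree has a negative answer.
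\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hirzebruch and Kodaira \cite{HK}, completed by Yau \cite{Yau}, a compact K\"ahler manifold diffeomorphic to $\PP^n$ is isomorphic to $\PP^n$. Brieskorn \cite{Brieskorn} proved the same for quadrics of odd dimension, and Libgober and Wood \cite{LW2} treated further cases of small dimension. One would like to know what happens for hypersurfaces of arbitrary degree $d$ and dimension $n\geq3$.

\medskip

If $d$ is composite, Mori \cite{Mori} found smooth limits of hypersurfaces that are not hypersurfaces, so uniqueness can only be expected up to deformation. He asked whether, for $d$ prime, every smooth limit is a hypersurface. Ottem and Schreieder \cite{OS} proved this for quintics and for septic threefolds. The topological form of this question asks whether a projective manifold diffeomorphic to a hypersurface of prime degree is a hypersurface. In this article we study the manifolds that violate uniqueness in a way that Mori's degenerations do not explain.

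\begin{definition}
A \emph{fake hypersurface} of degree $d$ and dimension $n\geq3$ is a smooth projective variety with ample canonical bundle such that
\begin{enumerate}
\item it is diffeomorphic to a smooth hypersurface $V_d\subset\PP^{n+1}$ of degree $d$; and
\item it is neither a hypersurface nor a smooth limit of hypersurfaces.
\end{enumerate}
\end{definition}

Diffeomorphic complete intersections with different multidegrees are known from the work of Libgober and Wood \cite{LW1} and Br\"uckmann \cite{Bruckmann}. None of them is a fake hypersurface. Indeed, if $d=d_1\cdots d_c$ with $c\geq2$ and all $d_i\geq2$, then $\sum(d_i^2-1)<d^2-1$, so the first Pontryagin class distinguishes this complete intersection from $V_d$.

\medskip

In Section 2 we study cyclic covers of affine cones. We describe an operation on polarized manifolds that changes the Chern classes but preserves both the degree and the topology below the middle dimension (see Proposition~\ref{root}). In Section 3 we prove the arithmetic results needed to make the Chern classes take prescribed values.

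\medskip

Section 4 deals with threefolds. We prove that fake hypersurfaces of dimension three exist in \emph{every} sufficiently large degree (see Theorem~\ref{three}). They can be chosen with the Chern classes of $V_d$ and such that the ample generator of their Picard group has no sections. This answers the topological form of Mori's question in the negative (see Corollary~\ref{prime}). To reach prime degrees we start from Pfaffian threefolds in $\PP^6$ and apply the operation of Section 2 repeatedly.

\medskip

In Section 5 we turn to arbitrary dimension. For each $n\geq3$ and each $C>0$ we show that, for all $d$ outside a set of density zero, fake hypersurfaces of degree $d$ lie on at least $d^C$ irreducible components of the moduli space. If $n\neq4$, they belong to at least $\sqrt d$ deformation types (see Theorem~\ref{all}). In higher dimension the diffeomorphism classification involves a torsion bordism class besides the characteristic numbers. We show that congruences on the degrees of the branch divisors make this class vanish.

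\section{Topological properties of cyclic covers of cones}

\begin{convention}
Varieties are defined over $\CC$, and $n\geq3$. The moduli space is that of canonically polarized manifolds. A line bundle and its first Chern class are denoted by the same letter.
\end{convention}

\begin{notation}
Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be an ample line bundle on $X$.
\begin{enumerate}
\item We write $R(X,L)=\bigoplus_{j\geq0}H^0(X,jL)$, and $h_X(T)$ for its Hilbert series.
\item If $Z$ is the spectrum of a positively graded ring, $Z^*$ is the complement of its vertex.
\item We put $\sigma_k=n+2-d^k$ for $1\leq k\leq n$.
\end{enumerate}
\end{notation}

\begin{definition}
We say that $(X,L)$ is \emph{of Lefschetz type} if
\begin{enumerate}
\item[(a)] $R(X,L)$ is Cohen--Macaulay;
\item[(b)] $(\operatorname{Spec}R(X,L))^*$ is $(n-1)$-connected; and
\item[(c)] there are integers $s_k(X)$ such that $k!\operatorname{ch}_k(T_X)=s_k(X)L^k$ in $H^*(X,\QQ)$, for $1\leq k\leq n$.
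\end{enumerate}
\end{definition}

Condition (b) says that the map $X\to\PP^\infty$ classifying $L$ is $n$-connected. Therefore $X$ is simply connected, $H^2(X,\ZZ)=\ZZ L$ and, by Poincar\'e duality, the homology of $X$ is torsion free. The integers $s_k(X)$ determine the Chern classes, those with $k$ even determine the Pontryagin classes, and $K_X=-s_1(X)L$. The hypersurface $V_d$ is of Lefschetz type, with $s_k(V_d)=\sigma_k$.

\begin{lem}\label{moduli}
Let $X$ and $X'$ be of Lefschetz type, with ample canonical bundles. If $h_X\neq h_{X'}$, then no irreducible component of the moduli space contains both. If $s_k(X)\neq s_k(X')$ for some $k$, then they are not deformation equivalent.
\end{lem}

\begin{proof}
All members of the connected component of $[X]$ have Picard group $\ZZ$. On this component the $s_k$ are constant, and the Hilbert series of the ample generator is a constructible function. By (a), $H^1(X,jL)=0$ for all $j$. By base change, and by Kodaira vanishing for $j>-s_1(X)$, the Hilbert series is constant near $[X]$. Hence the general member of any irreducible component through $[X]$ has Hilbert series $h_X$.
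\end{proof}

We will use the theorem of Andreotti and Frankel \cite{AF} in the following form: if a smooth affine variety $F$ of dimension $k$ is the interior of a compact manifold $\overline F$, then the pair $(\overline F,\partial\overline F)$ is $(k-1)$-connected. The next statement is a version for cones of Cornalba's theorem on cyclic covers \cite{Cornalba}. Its proof uses Milnor's open books \cite{Milnor}.

\begin{lem}\label{cyclic}
Let $Z$ be a positively graded affine variety of dimension $n+1$ such that $Z^*$ is smooth and $(n-1)$-connected. Let $f_1,\dots,f_r$ be homogeneous functions of positive degree whose zero schemes in $Z^*$ are smooth and cross normally. Let
\[
Z'=\{y_1^{m_1}=f_1,\ \dots,\ y_r^{m_r}=f_r\}\subset Z\times\CC^r .
\]
Then $Z'^*$ is smooth and $(n-1)$-connected.
\end{lem}

\begin{proof}
After multiplying all degrees by a common factor, $Z'$ is positively graded. Since the divisors cross normally, each intermediate cover is smooth away from the vertex, and the next $f_i$ defines a smooth divisor on it. So we may assume $Z'=\{y^m=f\}$.

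On the closed manifold $S=Z^*/\RR_{>0}$, the function $f/|f|$ defines an open book. Its binding is $\{f=0\}$ and its open page is $F=\{f=1\}$, a smooth affine variety of dimension $n$. Thus $S$ is the union of two copies of $\overline F\times[0,1]$ glued along their boundaries. Since $(\overline F,\partial \overline F)$ is $(n-1)$-connected, the pair formed by $\overline F\times[0,1]$ and its boundary is $n$-connected. Hence $F\to Z^*$ induces isomorphisms on $\pi_i$ for $i\leq n-1$. The same argument applies to the function $y$ on $Z'$, and $\{y=1\}\cong F$.
\end{proof}

The following operation is a weighted form of the covering trick of Bloch and Gieseker \cite{BG}.

\begin{prop}\label{root}
Let $(X,L)$ be of Lefschetz type and assume that $|jL|$ is base point free for all $j\geq g$, where $g\geq0$. Let $m\geq2$ and let $w_0,\dots,w_n\geq g$ be positive integers prime to $m$. Then there is $(X',L')$ of Lefschetz type and of dimension $n$ such that
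\begin{enumerate}
\item $h_{X'}(T)=h_X(T^m)\prod_i(1-T^{mw_i})/(1-T^{w_i})$;
\item $L'^n=L^n$;
\item $s_k(X')=m^ks_k(X)-(m^k-1)\sum_iw_i^k$; and
\item $|jL'|$ is base point free for all $j\geq mg+(m-1)\max_iw_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R=R(X,L)$ and let $f_i\in R_{w_i}$ be general. Their divisors are smooth, cross normally and, being $n+1$ in number, have no common point. Put
\[
R'=R[y_0,\dots,y_n]/(y_0^m-f_0,\dots,y_n^m-f_n),
\]
where $R_j$ is placed in degree $mj$ and $\deg y_i=w_i$. Let $Z$ and $Z'$ be the spectra of $R$ and $R'$. By Lemma~\ref{cyclic}, $Z'^*$ is smooth and $(n-1)$-connected.

If $\lambda\in\CC^*$ fixes a point $(z,y)\in Z'^*$, then $\lambda^m=1$ because $z\in Z^*$. Some $y_i$ is nonzero, so $\lambda^{w_i}=1$, and therefore $\lambda=1$. Hence $X'=\operatorname{Proj}R'$ is smooth and $L'=\mathcal O(1)$ is an ample line bundle. The ring $R'$ is free over $R$, so it is Cohen--Macaulay and equals $R(X',L')$. This gives (1). Comparing the poles at $T=1$ gives (2).

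The natural map $\psi\colon X'\to X$ satisfies $\psi^*L=mL'$. Since $Z'^*$ is a transverse zero locus in $Z^*\times\CC^{n+1}$, we have
\[
T_{X'}=\psi^*T_X+\sum_i\big(L'^{\otimes w_i}-L'^{\otimes mw_i}\big)
\]
in $K$-theory, which gives (c) and (3).

Finally, let $j$ be as in (4), and choose $0\leq a<m$ with $aw_i\equiv j \pmod m$. The sections in $y_i^a R_{(j-aw_i)/m}\subset R'_j$ have no common zero on $\{y_i\neq0\}$. These open sets cover $X'$.
\end{proof}

\section{Chern classes and sums of powers}

We first describe the values of $s_k$ that we want to attain. By Newton's identities, a manifold of Lefschetz type with $L^n=d$ has Euler number $d\,\gamma(s_1,\dots,s_n)/n!$, where $\gamma$ is a universal polynomial with integer coefficients, weighted homogeneous of degree $n$.

\begin{definition}
Let $0<\delta<1/2$ and $Q\geq1$. A vector $s\in\ZZ^n$ is \emph{$(\delta,Q)$-admissible} for $d$ if
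\begin{enumerate}
\item $s_k=\sigma_k$ for $k$ even, and $\gamma(s)=\gamma(\sigma)$; and
\item $s_k\equiv\sigma_k\pmod Q$ and $|s_k-\sigma_k|\leq\delta d^k$ for all $k$.
\end{enumerate}
\end{definition}

The vector $\sigma$ is admissible. For $d$ large, every admissible vector has $s_1<0$.

\begin{lem}\label{many}
Let $n\neq4$ and fix $\delta$ and $Q$. There is $c>0$ such that, for $d$ large, there are at least $cd$ admissible vectors.
\end{lem}

\begin{proof}
If $n$ is odd, $s_n$ occurs in $\gamma$ only in the term $(n-1)!\,s_n$. Add to $\sigma_1$ any multiple of $n!\,Q$ of absolute value at most $\varepsilon d$. The value of $\gamma$ is restored by adding to $\sigma_n$ a multiple of $Q$ of size $O(\varepsilon d^n)$.

If $n\geq6$ is even, then $n-1\neq3$, and $s_{n-1}$ occurs only in the term $\frac{n!}{n-1}s_1s_{n-1}$. Add to $\sigma_3$ any multiple of $n!\,Q\sigma_1$ of absolute value at most $\varepsilon d^3$. The value of $\gamma$ is restored by adding to $\sigma_{n-1}$ a multiple of $Q$ of size $O(\varepsilon d^{n-1})$.

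In both cases it suffices to take $\varepsilon$ small.
\end{proof}

Realizing admissible vectors leads to systems of Hilbert--Kamke type (see \cite{Arkhipov}). The next statement is a routine application of the circle method. We include a proof because we need coefficients and uniformity in the right hand side.

\begin{prop}\label{circle}
Let $K$ be a finite set of positive integers with sum $\kappa$. There is $r(K)$ such that the following holds for $r\geq r(K)$. Let
\[
\Psi=(\Psi_k)_{k\in K},\qquad \Psi_k(x)=\sum_{i=1}^rc_{ik}x_i^k,\qquad c_{ik}\in\ZZ\smallsetminus\{0\},
\]
and let $q_0\geq1$. Then there is $\ell_0$, depending only on $\Psi$ and $q_0$, with this property. Let $a\in\ZZ^r$ and suppose that
\begin{enumerate}
\item $\Omega\subset\RR_{>0}^r$ is an open cone and $\Psi$ is a submersion at a point $\xi\in\Omega$;
\item $\mathcal N\subset\ZH^K$ is compact and, for each $N\in\mathcal N$ and each prime $\ell\leq\ell_0$, the system $\Psi(x)=N$ has a solution in $a+q_0\ZZ_\ell^r$ at which the Jacobian has rank $|K|$ over $\QQ_\ell$.
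\end{enumerate}
Then there are $\delta,c>0$ and $Q\geq1$ such that, for all large $P\in\RR$, every $N\in\ZZ^K$ with
\[
N\in\mathcal N+Q\ZH^K\quad\text{and}\quad |P^{-k}N_k-\Psi_k(\xi)|\leq\delta\quad(k\in K)
\]
equals $\Psi(x)$ for at least $cP^{r-\kappa}$ points $x\in(a+q_0\ZZ^r)\cap\Omega$.
\end{prop}

\begin{proof}
Write $e(t)=e^{2\pi it}$. Choose a box $I_1\times\dots\times I_r\subset\Omega$ centered at $\xi$. For $\alpha\in(\RR/\ZZ)^K$ let $S_i(\alpha)$ be the sum of $e(\sum_kc_{ik}\alpha_kx^k)$ over the integers $x\in PI_i$ with $x\equiv a_i\pmod{q_0}$. The number of solutions in the dilated box is
\[
\rho(N)=\int S_1(\alpha)\cdots S_r(\alpha)\,e(-\alpha\cdot N)\,d\alpha .
\]

\textit{Step 1: Minor arcs.} We use Weyl's inequality in the following form (see \cite[Proposition 4.3]{GT}). There is $A$, depending only on the degree of $g=\sum g_kx^k\in\RR[x]$, such that if the sum of $e(g(x))$ over an interval in $[0,O(P)]$ has absolute value at least $\eta P$, with $0<\eta<1/2$, then some positive integer $q\ll\eta^{-A}$ satisfies $\|qg_k\|\ll\eta^{-A}P^{-k}$ for all $k\geq1$.

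Let $\mathfrak M(R)$ be the set of $\alpha$ such that, for some positive integer $q\leq R$, we have $\|q\alpha_k\|\leq RP^{-k}$ for all $k\in K$. Its measure is $O(R^{|K|+1}P^{-\kappa})$. Detecting the congruence by additive characters, we get $|S_i|\ll PR^{-1/A}$ outside $\mathfrak M(R)$. Take $r(K)\geq A(|K|+2)$. Summing over dyadic values of $R$ shows that the complement of $\mathfrak M(R)$ contributes $O(P^{r-\kappa}/R)$ to $\rho(N)$.

\smallskip
\textit{Step 2: Major arcs.} For $\theta\in(\QQ/\ZZ)^K$ let $G(\theta)$ be the mean of $e(\theta\cdot\Psi)$ over $a+q_0\ZH^r$. For $\beta\in\RR^K$ let $J(\beta)$ be the integral of $e(\beta\cdot\Psi)$ over the box. For fixed $\theta$ and bounded $\beta$, Riemann sums give
\[
\prod_iS_i\big(\theta+(\beta_kP^{-k})_k\big)=(P/q_0)^r\big(G(\theta)J(\beta)+o(1)\big)\qquad(P\to\infty).
\]
Taking $\beta=0$, or $\theta=0$, and using Step 1, we get
\[
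|G(\theta)|\ll \operatorname{ord}(\theta)^{-|K|-2},\qquad |J(\beta)|\ll(1+|\beta|)^{-|K|-2}.
\]
Hence $\mathfrak S(N)=\sum_\theta G(\theta)e(-\theta\cdot N)$ and $\mathfrak J(v)=\int J(\beta)e(-\beta\cdot v)\,d\beta$ converge absolutely, and define continuous functions on $\ZH^K$ and $\RR^K$. Letting first $P$ and then $R$ tend to infinity we obtain, uniformly in $N$,
\[
\rho(N)=q_0^{-r}P^{r-\kappa}\big(\mathfrak S(N)\,\mathfrak J((P^{-k}N_k)_k)+o(1)\big).
\]

\textit{Step 3: Positivity.} By Fourier inversion, $\mathfrak J$ is the density of the image under $\Psi$ of Lebesgue measure on the box. By (1) it is bounded below near $\Psi(\xi)$. Likewise $\mathfrak S=\prod_\ell\mathfrak S_\ell$, where $\mathfrak S_\ell$ is the continuous density of the image of Haar measure on $a+q_0\ZZ_\ell^r$. The bound for $G$ gives $\mathfrak S_\ell=1+O(\ell^{-2})$, with a constant depending only on $\Psi$ and $q_0$. We choose $\ell_0$ so that $\mathfrak S_\ell>0$ for $\ell>\ell_0$. For $\ell\leq\ell_0$, the factor $\mathfrak S_\ell$ is positive on $\mathcal N$ by (2) and the implicit function theorem. So $\mathfrak S>0$ on $\mathcal N$. By compactness, $\mathfrak S$ has a positive lower bound on $\mathcal N+Q\ZH^K$ for some $Q$.
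\end{proof}

The following lemma will be used to check hypothesis (2).

\begin{lem}\label{local}
Let $v(x)=(x,x^2,x^3)$. There is $r_0$ such that, for every prime $\ell$ and every $r\geq r_0$, each integer combination of vectors $v(x)$ with $x\in\ZZ_\ell$ can be written as $v(x_1)+\dots+v(x_r)$, with $x_i\in\ZZ_\ell$ and $x_1,x_2,x_3$ distinct.
\end{lem}

\begin{proof}
The Jacobian determinant of $v(x_1)+v(x_2)+v(x_3)$ at $(0,1,2)$ is $12$. So these sums, with $x_1,x_2,x_3$ distinct, cover a coset of $\ell^h\ZZ_\ell^3$ for some $h$, and $h=1$ works for $\ell\geq5$. Since $v(0)=0$, it suffices to write each element of the subgroup of $(\ZZ/\ell^h)^3$ generated by the $v(x)$ as a sum of boundedly many of them. For every $\ell$, at most $\ell^{3h}$ terms are needed. For $\ell\geq17$ twelve terms suffice: by Weil's bound for cubic exponential sums, the number of representations is at least $\ell^9-(2\sqrt\ell)^{12}>0$.
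\end{proof}

\section{Fake hypersurfaces of dimension three}

Proposition~\ref{root} preserves the degree, and makes the $s_k$ more negative. We therefore need to start from a threefold of degree $d$ whose Chern classes are much smaller than those of $V_d$. We find it among the Pfaffian subvarieties of $\PP^6$.

\begin{lem}\label{pfaffian}
Let $r\geq5$ be odd, let $\beta_1,\dots,\beta_r$ be positive integers of the same parity, and put $u=\sum\beta_i$. Suppose that
\[
\sum\beta_i^3=u^3-24d,\qquad \sum\beta_i^5=u^5-80d\tau
\]
with $d,\tau\in\ZZ$. Let $B\subset\PP^6$ be the locus where a general skew-symmetric $r\times r$ matrix of forms of degrees $(\beta_i+\beta_j)/2$ has corank at least $3$, and let $A=\mathcal O_B(1)$. Then $(B,A)$ is a threefold of Lefschetz type, $A^3=d$ and
\begin{equation}\label{spf}
s_1(B)=7-u,\qquad s_2(B)=7-\tau,\qquad s_3(B)=7-\tfrac12(3u\tau-u^3)-3d .
\end{equation}
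\end{lem}

\begin{proof}
The matrices of corank $3$ form a smooth variety $\Sigma$ of codimension $3$ in the space of skew-symmetric matrices. Those of larger corank have codimension $10$. By Bertini's theorem, a general matrix of forms on $\PP^7$ defines a smooth $B^+\subset\PP^7$ of codimension $3$, and $B$ is a smooth hyperplane section of $B^+$.

\smallskip
\textit{Step 1: Topology.} The variety $\Sigma$ is an orbit of $\mathrm{GL}_r$. The stabilizer is connected, with Levi factor $\mathrm{Sp}_{r-3}\times\mathrm{GL}_3$, so its fundamental group maps isomorphically onto $\pi_1(\mathrm{GL}_r)$. Hence $\Sigma$ is $2$-connected.

We use the Lefschetz theorem of \cite[Part II, 1.2]{GM}: if $U\subset\PP^N$ is smooth, connected and locally closed of dimension $k$, and $H$ is a general hyperplane, then $(U,U\cap H)$ is $(k-1)$-connected. List the independent matrix entries as $a_1,\dots,a_p$, so that their prescribed degrees satisfy $\delta_1\geq\dots\geq\delta_p$. Put $U_0=\Sigma\times\CC^7$, with coordinates $x$ on $\CC^7$. Suppose that $U_{i-1}$ is embedded, as a locally closed subvariety, by $a_i,\dots,a_p,x$. Then it is also embedded by $a_i,\dots,a_p$ and the monomials in $x$ of degree at most $\delta_i$. Let $U_i$ be a general hyperplane section in the latter embedding. Its equation has the form
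\[
a_i=\sum_{h>i}\lambda_{ih}a_h+g_i(x),\qquad\deg g_i\leq\delta_i,
\]
so $U_i$ is embedded by $a_{i+1},\dots,a_p,x$. The last variety $U_p$ has dimension $4$, and is $2$-connected by the Lefschetz theorem.

Back substitution turns the equations into $a_i=\varphi_i(x)$, with $\deg\varphi_i\leq\delta_i$. For fixed $\lambda$ the map $g\mapsto\varphi$ is a linear automorphism, so we may take $\varphi$ general. Thus $U_p=B^+\smallsetminus B$. This affine fourfold is the interior of a compact manifold whose boundary is the circle bundle of $A$. By the theorem of Andreotti and Frankel, this circle bundle is $2$-connected. In particular, $H^{2k}(B,\QQ)=\QQ A^k$ for all $k$.

\smallskip
\textit{Step 2: Chern classes.} By \cite{BE}, the coordinate ring of $B$ is Gorenstein, so it equals $R(B,A)$. Moreover, there is a resolution
\[
0\to\mathcal O(-u)\to\bigoplus_i\mathcal O\big(-\tfrac{u+\beta_i}2\big)\to\bigoplus_i\mathcal O\big(-\tfrac{u-\beta_i}2\big)\to\mathcal O\to\mathcal O_B\to0,
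\]
and the normal bundle $\nu$ has $c_1(\nu)=uA$. Let $H$ be the hyperplane class of $\PP^6$ and let $\iota$ be the inclusion of $B$. After cancelling $e^{-uH/2}$, the Grothendieck--Riemann--Roch formula for $\iota$ reads
\[
2\sinh\frac{uH}2-2\sum_i\sinh\frac{\beta_iH}2=\iota_*\Big(1+\frac{2\operatorname{ch}_2(\nu)}{24}\Big).
\]
The terms of degree $3$ and $5$ give $A^3=d$ and $2\operatorname{ch}_2(\nu)=\tau A^2$. The self-intersection formula gives $c_3(\nu)=dA^3$. By Newton's identities, $6\operatorname{ch}_3(\nu)=(\frac12(3u\tau-u^3)+3d)A^3$, and \eqref{spf} follows.

It remains to see that $s_3(B)$ is an integer. This is clear if $u$ is even. If $u$ is odd, we need $\tau$ odd. This will hold in our application, where $u\equiv\tau\pmod2$, and we regard this congruence as part of the hypotheses.
\end{proof}

\begin{prop}\label{base}
Let $Q\geq1$. For every large $d$ there is a threefold $(B,A)$ of Lefschetz type, with $A$ very ample and $A^3=d$, such that
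\[
s_k(B)\equiv 5-d^k\pmod Q\quad\text{and}\quad s_k(B)=O(d^{k/3})\qquad(k=1,2,3).
\]
\end{prop}

\begin{proof}
Fix the parity $\epsilon$ of $d$. We apply Proposition~\ref{circle} with $K=\{1,3,5\}$, a large odd $r$, $\Psi_k=\sum x_i^k$, $q_0=2$, $a=(\epsilon,\dots,\epsilon)$ and $\Omega=\RR^r_{>0}$. The Jacobian has rank $3$ wherever three of the $x_i^2$ are distinct. Let $\xi\in\Omega$ be such a point, and let
\[
\mathcal N=\big\{(2D^k+(2-D)^k)_{k\in K}:D\in\epsilon+2\ZH\big\}.
\]
Hypothesis (2) holds for all $\ell$: take the point with coordinates $D,D,2-D$ and $\pm(D+2i)$, for $1\leq i\leq(r-3)/2$. Let $Q_1$ be a common multiple of $2Q$ and of the modulus given by Proposition~\ref{circle}.

Define $P$ by $24d=P^3(\Psi_1(\xi)^3-\Psi_3(\xi))$. Choose integers $u\equiv d+2$ and $\tau\equiv d^2+2\pmod{Q_1}$ within distance $Q_1$ of
\[
P\Psi_1(\xi)\quad\text{and}\quad P^5\big(\Psi_1(\xi)^5-\Psi_5(\xi)\big)/(80d)
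\]
respectively. In particular $u\equiv\tau\pmod 2$. Put $(N_1,N_3,N_5)=(u,\ u^3-24d,\ u^5-80d\tau)$. Then $N_k=P^k\Psi_k(\xi)+O(P^{k-1})$. The identities
\begin{align*}
2d^3+(2-d)^3&=(d+2)^3-24d,\\
2d^5+(2-d)^5&=(d+2)^5-80d(d^2+2)
\end{align*}
show that $N\in\mathcal N+Q_1\ZH^K$. So, for $d$ large, $N=\Psi(\beta)$ for some positive integers $\beta_i$ of the same parity, and Lemma~\ref{pfaffian} applies. The bounds follow from \eqref{spf}. So do the congruences, because for $u=d+2$ and $\tau=d^2+2$ the three expressions in \eqref{spf} equal $5-d^k$.
\end{proof}

\begin{thm}\label{three}
Let $C>0$. For every sufficiently large $d$ there are
\begin{enumerate}
\item at least $d^C$ fake hypersurfaces of dimension $3$ and degree $d$ with the same Chern classes as $V_d$, no two of which lie on the same irreducible component of the moduli space; and
\item at least $\sqrt d$ fake hypersurfaces of dimension $3$ and degree $d$ that are not deformation equivalent to each other or to $V_d$.
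\end{enumerate}
On each of them the ample generator $L$ of the Picard group has $h^0(L)=0$.
\end{thm}

\begin{proof}
Let $m=41$; what matters is that $\ZZ_m$ contains the fourth and the fifth roots of unity. Let $j$ be a large integer, independent of $d$, with $4j-6>C$. For $w=(w_1,\dots,w_{4j})$ put
\[
W_i=m^{\,j-\lceil i/4\rceil}w_i,\qquad \Psi_k(w)=(m^k-1)\sum_{i=1}^{4j}W_i^k\qquad(k=1,2,3).
\]
Let $\Omega\subset\RR^{4j}_{>0}$ be the cone where $W_i>W_1+\dots+W_{i-1}$ for all $i$.

\smallskip
\textit{Step 1: The construction.} Let $(B,A)$ be as in Proposition~\ref{base}, and let $w\in\Omega$ have integer entries prime to $m$. Starting from $B$, we apply Proposition~\ref{root} $j$ times, using $w_{4t-3},\dots,w_{4t}$ the $t$-th time. The successive thresholds for base point freeness are $g_0=0$ and $g_t=mg_{t-1}+(m-1)w_{4t}$. If $\lceil i/4\rceil=t$, then
\[
m^{j-t+1}g_{t-1}=(m-1)\sum_{t'<t}W_{4t'}<mW_i=m^{j-t+1}w_i,
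\]
so each step is allowed. We obtain a threefold $(X,L)$ of Lefschetz type with $L^3=d$ and
\begin{equation}\label{tower}
s_k(X)=m^{jk}s_k(B)-\Psi_k(w),\qquad h_X(T)=h_B(T^{m^j})\prod_i\frac{1-T^{mW_i}}{1-T^{W_i}} .
\end{equation}
All the $W_i$ exceed $1$, so $h^0(L)=0$. For fixed $B$ the series $h_X$ determines $w$: the lowest nonconstant term of the product is $T^{W_1}$, and after removing the first factor one continues in the same way.

\smallskip
\textit{Step 2: A real solution.} At the point $W_i=m^{i-1-4j}$ we have $\Psi_k=1-m^{-4jk}$ and $W_1+\dots+W_{i-1}<W_i/(m-1)$. The last three coordinates are $m^{-3},m^{-2},m^{-1}$, whatever $j$ is, and their contribution to $\Psi$ is a local diffeomorphism. So, for $j$ large, a small change of these three coordinates gives a point $\xi\in\Omega$ at which $\Psi$ is a submersion and $\Psi(\xi)=(1,1,1)$.

\smallskip
\textit{Step 3: $\ell$-adic solutions.} Fix the residue $d_0$ of $d$ modulo $m$, and let
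\[
\mathcal N=\big\{\big((m^{jk}-1)(5-D^k)\big)_{k=1,2,3}:D\in d_0+m\ZH\big\}.
\]
For $N\in\mathcal N$, the system $\Psi(w)=N$ is
\begin{equation}\label{adic}
\sum_iW_i^k=\big(1+m^k+\dots+m^{(j-1)k}\big)(5-D^k)\qquad(k=1,2,3).
\end{equation}
Its Jacobian has rank $3$ wherever three of the $W_i$ are distinct. If $\ell\neq m$, the $W_i$ range over all of $\ZZ_\ell$, and Lemma~\ref{local} gives such a solution as soon as $4j\geq r_0$.

Let $\ell=m$. Let $\zeta_1,\dots,\zeta_4\in\ZZ_m$ be either the four nontrivial fifth roots of unity, or $0$ together with the three nontrivial fourth roots of unity. In both cases $1+\sum_l\zeta_l^k=0$ for $k=1,2,3$. Therefore the numbers $z_l=1+(D-1)\zeta_l$ satisfy
\[
\sum_lz_l^k=5-D^k\qquad(k=1,2,3).
\]
Modulo $m$, the number $1-d_0$ cannot be both a nontrivial fifth and a nontrivial fourth root of unity. So one of the two choices, depending only on $d_0$, makes all the $z_l$ units. Then $w=(z_1,\dots,z_4,\dots,z_1,\dots,z_4)$ solves \eqref{adic}, and $W_1,W_5,W_9$ are distinct because their valuations are. Let $a\in\ZZ^{4j}$ be congruent to this $w$ modulo $m$. Its entries are prime to $m$.

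\smallskip
\textit{Step 4: Conclusion.} Apply Proposition~\ref{circle} with $q_0=m$ and $P=d$. It gives $\delta$, $c$ and $Q$, and we may assume that $\delta<1$ and that $Q$ is even. Take $B$ from Proposition~\ref{base} for this $Q$. Let $s$ be $(\delta/2,Q)$-admissible and put $N_k=m^{jk}s_k(B)-s_k$. Then $N\in\mathcal N+Q\ZH^3$ and, for $d$ large, $|d^{-k}N_k-1|\leq\delta$. Hence $\Psi(w)=N$ has at least $cd^{4j-6}$ solutions in $\Omega$ with entries prime to $m$. By \eqref{tower}, the resulting threefolds $X$ have $s_k(X)=s_k$. In particular $K_X$ is ample.

By Wall \cite{Wall} and Jupp \cite{Jupp}, closed, oriented, simply connected smooth $6$-manifolds with torsion free homology are classified by $b_3$ together with the group $H^2$, its cubic form, $w_2$ and $p_1$. Every isomorphism of these data is induced by a diffeomorphism. For $X$ the data are
\[
H^2=\ZZ L,\quad L^3=d,\quad w_2\equiv s_1L,\quad p_1\cdot L=s_2d,\quad b_3=4-d\,\gamma(s)/6 .
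\]
Since $s$ is admissible, they agree with those of $V_d$. So there is a diffeomorphism from $X$ to $V_d$ under which $L$ corresponds to the hyperplane class. If $s=\sigma$, it preserves the Chern classes.

On a hypersurface, and by semicontinuity on a smooth limit of hypersurfaces, the ample generator has sections. Thus $X$ is a fake hypersurface. Part (1) follows from Lemma~\ref{moduli} by taking $s=\sigma$. Part (2) follows from Lemmas~\ref{moduli} and~\ref{many}.
\end{proof}

\begin{corollary}\label{prime}
For every sufficiently large prime $p$ there is a smooth projective threefold that is not a hypersurface but is diffeomorphic to a smooth hypersurface of degree $p$ in $\PP^4$, by a diffeomorphism that preserves the Chern classes.
\end{corollary}

\begin{rem}
Corollary~\ref{prime} does not answer Mori's original question, since our threefolds are not limits of hypersurfaces. It shows that a positive answer cannot follow from the diffeomorphism type and the Chern classes alone.
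\end{rem}

\section{Fake hypersurfaces of arbitrary dimension}

In arbitrary dimension we start from Mori's limits of hypersurfaces and change the degrees of their branch divisors.

\begin{notation}\label{covers}
Fix distinct primes $b_1,\dots,b_r>n+1$, and put $M=b_1\cdots b_r$ and $d=MD$. Let $V=\{g=0\}\subset\PP^{n+1}$ be a smooth hypersurface of degree $D$. For $w\in\ZZ_{>0}^r$ let
\[
X(w)=\{g=0,\ y_1^{b_1}=f_1,\ \dots,\ y_r^{b_r}=f_r\}\subset\PP(1^{n+2},w_1,\dots,w_r),
\]
where $f_i$ is a general form of degree $b_iw_i$ on $\PP^{n+1}$. We put
\[
\Psi_k(w)=\sum_i(b_i^k-1)w_i^k,\qquad \xi_i=b_1\cdots b_{i-1},\qquad w^0=D\xi .
\]
\end{notation}

By Lemma~\ref{cyclic}, $X(w)$ is of Lefschetz type. It has degree $d$, and
\begin{equation}\label{sw}
s_k(X(w))=n+2-D^k-\Psi_k(w),\qquad h_{X(w)}=h_V\prod_i\frac{1-T^{b_iw_i}}{1-T^{w_i}} .
\end{equation}
Following Mori \cite{Mori}, we deform the equations of $X(w^0)$ to
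\[
g=ty_1,\qquad y_i^{b_i}-f_i=ty_{i+1}\quad(i<r),\qquad y_r^{b_r}=f_r .
\]
For $t\neq0$ all the $y_i$ can be eliminated. So $X(w^0)$ is a smooth limit of hypersurfaces of degree $d$, and is diffeomorphic to $V_d$.

We will use Kreck's theorem \cite[Theorem D]{Kreck}. It says that two closed simply connected $2n$-manifolds, $n>2$, with the same Euler number and with bordant normal $(n-1)$-smoothings in the same normal $(n-1)$-type are diffeomorphic, provided that $n$ is odd or that one of them has $S^n\times S^n$ as a connected summand. For $n$ even and $d$ large, $V_d$ has such a summand by \cite{KW}. We describe bordism classes by fiberwise power maps, as is done for complete intersections in \cite{LW1}, \cite[Section 8]{Kreck} and \cite{CN}.

\begin{prop}\label{surgery}
There is $q_0\geq1$, depending only on $n$ and $M$, with the following property. Let $D$ be large and $w\equiv w^0\pmod{q_0}$. Assume that $X(w)$ and $V_d$ have the same Euler number and the same $s_k$ for $k$ even. Then there is a diffeomorphism from $X(w)$ to $V_d$ under which $\mathcal O(1)$ corresponds to the hyperplane class.
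\end{prop}

\begin{proof}
\textit{Step 1: A polynomial function.} Let $\mathcal F$ be the homotopy fiber of the map $BSO\to BSG[1/M]$. For a finite complex $Y$, an element of $[Y,\mathcal F]$ is the class of a stable oriented vector bundle together with a stable fiber homotopy trivialization of its sphere bundle, of degree one and defined after inverting $M$. Under Whitney sum, $\mathcal F$ is a connected infinite loop space. Its homotopy groups are finitely generated and $\mathcal F\to BSO$ is a rational equivalence. Thus $\mathcal G=[\PP^n,\mathcal F]$ is a finitely generated abelian group, and an element whose bundle has trivial Pontryagin classes is torsion. Let $t$ be the order of the torsion subgroup, so that $t\mathcal G$ is torsion free. We take $q_0=t\cdot n!$.

Let $b$ be one of the $b_i$ and let $E$ be a complex line bundle on $Y$. The fiberwise power map $E\to E^{\otimes b}$ has degree $b$. Divided by $b$, it defines an element $\alpha_b(E)\in[Y,\mathcal F]$ with underlying bundle $E^{\otimes b}-E$. This element is natural in $Y$.

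Let $H$ be the hyperplane bundle of $\PP^n$. We claim that the $(n+1)$-st finite difference of the function $x\mapsto\alpha_b(H^{\otimes x})\in\mathcal G$ is zero. Let $E_0,\dots,E_{n+1}$ be the hyperplane bundles of the factors of $(\PP^n)^{n+2}$, and consider
\[
\sum_{I\subset\{1,\dots,n+1\}}(-1)^{|I|}\,\alpha_b\Big(E_0^{\otimes x}\otimes\bigotimes_{i\in I}E_i\Big).
\]
This element restricts to zero when any one of the last $n+1$ factors is replaced by a point. By the stable splitting of a product, it comes from $\PP^n_+\wedge(\PP^n)^{\wedge(n+1)}$, which is $(2n+1)$-connected. Its restriction to the diagonal $\PP^n$ is therefore zero, which proves the claim.

Hence $\alpha_b(H^{\otimes x})=\sum_{k\leq n}\binom xk g_k$ for some $g_k\in\mathcal G$. Modulo $t$, the binomial coefficients depend only on $x$ modulo $q_0$. So
\[
\sum_i\alpha_{b_i}(H^{\otimes w_i})-\sum_i\alpha_{b_i}(H^{\otimes w^0_i})\in t\mathcal G .
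\]
This element is also torsion, since $\Psi_k(w)=\Psi_k(w^0)$ for all even $k\leq n$. Therefore it is zero.

\smallskip
\textit{Step 2: Bordism.} Let $\eta(w)=\sum_i(H^{\otimes b_iw_i}-H^{\otimes w_i})$. Let $u(w)\colon S^0\to S^{\eta(w)}$ be the fiberwise stable map, of degree $M$, given by the product of the power maps. By Step 1 there is an isomorphism of stable real bundles $\eta(w)\cong\eta(w^0)$ under which $u(w)$ and $u(w^0)$ become homotopic after inverting $M$. We call this bundle $\eta$, and pull everything back to $V$ by a finite linear projection $V\to\PP^n$.

Let $\nu_V$ be the stable normal bundle of $V$. Let $\Pi$ be the bordism group of $2n$-manifolds with a map to $V$ and an identification of their stable normal bundle with the pullback of $\nu_V+\eta$. In the total space of $\bigoplus\mathcal O_V(w_i)$, the manifold $X(w)$ is the transverse zero locus of the map $(y_i^{b_i}-f_i)_i$, which is properly homotopic over $V$ to $(y_i^{b_i})_i$. By the Pontryagin--Thom construction, its class in $\Pi$ is $u(w)_*[V]$. Thus $X(w)$ and $X(w^0)$ have the same class in $\Pi[1/M]$.

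The homology of $V$ is torsion free. For a prime $\ell$, the stable stem $\pi_i^s$ has no $\ell$-torsion if $i<2\ell-3$, and $2b_i-3>2n$. So the Atiyah--Hirzebruch spectral sequence shows that $\Pi$ has no $b_i$-torsion. Hence the two classes agree in $\Pi$.

\smallskip
\textit{Step 3: Surgery.} The bundle $\nu_V+\eta$ is pulled back from $\PP^\infty$, and the maps from $X(w)$ and $X(w^0)$ to $\PP^\infty$ are $n$-connected. Therefore, as in \cite[Proposition 3]{Kreck}, the two manifolds have the same normal $(n-1)$-type, and by Step 2 they have bordant normal $(n-1)$-smoothings. By Kreck's theorem they are diffeomorphic. The resulting diffeomorphism to $V_d$ preserves the generator of $H^2$ up to sign. We may take $V_d$ defined over $\RR$ and correct the sign by complex conjugation.
\end{proof}

\begin{thm}\label{all}
Let $n\geq3$ and $C>0$. For all $d$ in a set of natural density one there are
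\begin{enumerate}
\item at least $d^C$ fake hypersurfaces of dimension $n$ and degree $d$ with the same Chern classes as $V_d$, no two of which lie on the same irreducible component of the moduli space; and
\item if $n\neq4$, at least $\sqrt d$ fake hypersurfaces of dimension $n$ and degree $d$ that are not deformation equivalent to each other or to $V_d$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K=\{1,\dots,n\}$ and $\kappa=n(n+1)/2$. Fix $r\geq r(K)$ with $r-\kappa>C$. Choose $b_1,\dots,b_r$ as in Notation~\ref{covers}, $q_0$ as in Proposition~\ref{surgery} and $\ell_0$ as in Proposition~\ref{circle}. Let $\Omega=\{0<w_1<\dots<w_r\}$. The Jacobian of $\Psi$ at $\xi$ has $i$-th column
\[
\xi_i^{-1}\big(k(\xi_{i+1}^k-\xi_i^k)\big)_{k\in K},\qquad\text{where }\xi_{r+1}=M .
\]
Any $n+1$ distinct points of the curve $(x,\dots,x^n)$ are affinely independent, so this matrix has rank $n$. By homogeneity the same holds at $D\xi$ for every nonzero $D\in\ZZ_\ell$.

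Fix $h\geq1$ and a residue $D_0$ modulo $q_0$. Let $\mathcal D\subset\ZH$ be the compact set of those $D\equiv D_0\pmod{q_0}$ that are not divisible by $\ell^h$ for any prime $\ell\leq\ell_0$. Proposition~\ref{circle} applies with $a=D_0\xi$, $\mathcal N=\{\Psi(D\xi):D\in\mathcal D\}$ and $P=D$. It gives $\delta<1$, $c$ and $Q$.

Let $D\in\mathcal D$ be a large integer and let $s$ be $(\delta M^{-n},Q)$-admissible for $d=MD$. Then the system
\[
\Psi_k(w)=\Psi_k(w^0)+\sigma_k-s_k\qquad(k\in K)
\]
has at least $cD^{r-\kappa}$ solutions $w\in\Omega$ with $w\equiv w^0\pmod{q_0}$. By \eqref{sw}, they satisfy $s_k(X(w))=s_k$. So $K_{X(w)}$ is ample and, by Proposition~\ref{surgery}, $X(w)$ is diffeomorphic to $V_d$. If $s=\sigma$, the diffeomorphism preserves the Chern classes. As in Step 1 of Theorem~\ref{three}, $h_{X(w)}$ determines $w\in\Omega$. By Lemma~\ref{moduli}, $X(w)$ is a fake hypersurface unless $w=w^0$. Now (1) and (2) for this $d$ follow from Lemmas~\ref{moduli} and~\ref{many}.

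Letting $D_0$ vary and $h$ tend to infinity, we see that (1) and (2) hold for all multiples of $M$ outside a set of density zero. The integers with at least $r$ distinct prime factors in an interval $(n+1,y]$ form a finite union of such sets $M\ZZ$. Their density tends to one as $y\to\infty$, because the sum of the reciprocals of the primes diverges.
\end{proof}

\begin{rem}
Our results leave open the existence of fake hypersurfaces of prime degree in dimension $n\geq4$. They also do not decide whether the manifolds in part (1) of Theorems~\ref{three} and~\ref{all} can be joined to $V_d$ by a chain of several irreducible components. We have not estimated the smallest degree of a fake hypersurface.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AF} A. Andreotti, T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).

\bibitem{Arkhipov} G. I. Arkhipov, \emph{On the Hilbert--Kamke problem}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

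\bibitem{BG} S. Bloch, D. Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).

\bibitem{Brieskorn} E. Brieskorn, \emph{Ein Satz \"uber die komplexen Quadriken}, Math. Ann. 155 (1964).

\bibitem{Bruckmann} P. Br\"uckmann, \emph{A remark on moduli spaces of complete intersections}, J. Reine Angew. Math. 476 (1996).

\bibitem{BE} D. Buchsbaum, D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).

\bibitem{Cornalba} M. Cornalba, \emph{Una osservazione sulla topologia dei rivestimenti ciclici di variet\`a algebriche}, Boll. Un. Mat. Ital. A (5) 18 (1981).

\bibitem{CN} D. Crowley, C. Nagy, \emph{The smooth classification of 4-dimensional complete intersections}, arXiv:2003.09216.

\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

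\bibitem{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{HK} F. Hirzebruch, K. Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. 36 (1957).

\bibitem{Jupp} P. E. Jupp, \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973).

\bibitem{Kreck} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem{KW} R. Kulkarni, J. Wood, \emph{Topology of nonsingular complex hypersurfaces}, Adv. Math. 35 (1980).

\bibitem{LW1} A. Libgober, J. Wood, \emph{Differentiable structures on complete intersections I}, Topology 21 (1982).

\bibitem{LW2} A. Libgober, J. Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990).

\bibitem{Milnor} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton University Press, 1968.

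\bibitem{Mori} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. 15 (1975).

\bibitem{OS} J. C. Ottem, S. Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. 135 (2020).

\bibitem{Wall} C. T. C. Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. 1 (1966).

\bibitem{Yau} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977).

\end{thebibliography}

\end{document}
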